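\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\as}{\mathcal A}
\newcommand{\cs}{\mathcal C}
\newcommand{\fs}{\mathcal F}
\newcommand{\es}{\mathcal E}
\newcommand{\rs}{\mathcal R}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Optimal simply connected sets for Neumann eigenvalues]
{An existence result for the maximization of Neumann eigenvalues on simply connected sets in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
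We show that, for every $k\ge1$, the $k$-th Neumann eigenvalue of the Laplacian attains its maximum among planar open sets of given area whose components are simply connected, and that a maximizer can be chosen bounded. No bound on the perimeter, no convexity and no uniform regularity is imposed. The main point is to produce a maximizing sequence which loses no area in the limit; this is the condition that governs the stability of planar Neumann problems under boundary variations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper contains an existence result for a shape optimization problem with Neumann conditions on the free boundary. For an open set $\Om\subset\R^2$ of finite area let
$$
\mu_k(\Om):=\inf_{\substack{V\subset H^1(\Om)\\ \dim V=k+1}}\ \max_{\phi\in V\setminus\{0\}}\frac{\int_\Om|\nabla\phi|^2}{\int_\Om\phi^2},
$$
and let $\mathcal S$ be the class of such sets whose components are all simply connected.

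\begin{theorem}\label{main}
For every $k\ge1$ there is a bounded set $\Om_k\in\mathcal S$, with at most $k$ components, such that
$$
|\Om|\,\mu_k(\Om)\le|\Om_k|\,\mu_k(\Om_k)\qquad\text{for every }\Om\in\mathcal S.
$$
\end{theorem}

For $k=1$ the disc is optimal (Szeg\H o \cite{Sz}), and for $k=2$ two equal discs are (Girouard, Nadirashvili and Polterovich \cite{GNP}), so several components must be allowed. Weinberger \cite{W1} and Bucur and Henrot \cite{BH} removed the topological restriction in these two cases. For $k\ge3$ there are numerical candidates \cite{AF}, but to our knowledge existence was known only in classes with built-in compactness, such as convex sets (see \cite{BHM}), or after relaxation. Bucur, Martinet and Oudet \cite{BMO} proved that optimal \emph{densities} exist, and their computations suggest that these need not be characteristic functions. Theorem \ref{main} does not settle the problem without topological constraint, and it says nothing about the regularity of $\partial\Om_k$.

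For Dirichlet conditions, a bound on the number of holes gives compactness by \v Sver\'ak's theorem \cite{Sv}. For Neumann conditions, Bucur and Varchon \cite{BV} showed that under the same bound stability is equivalent to the convergence of the areas. This was extended to nonlinear equations by Dal Maso, Ebobisse and Ponsiglione \cite{DMEP} and, through a density theorem, by Giacomini and Trebeschi \cite{GT}, whose paper is our starting point. As noted in \cite{GT} for the optimal cutting problem, the areas are not known to converge along an optimizing sequence. There the question can be bypassed. For Theorem \ref{main} it cannot: eigenvalues are upper semicontinuous, but area can be lost in fine combs, or along a crack which fills a set of positive measure in the limit. Such cracks cannot simply be erased, since they may be what keeps the domain simply connected.

We describe the thin part of a domain by a load on the boundary of its thick part. An exterior obstacle problem gives the largest area compatible with a given load. Two operations are then played against each other. \emph{Combing} discards parts of the domain at hyperbolic distance $T$ from a base point, and lowers the eigenvalues by at most $e^{-cT}$. If area is being lost, we can then \emph{fill a bay} between two flow lines of the exterior problem. This keeps the domain simply connected and gains $e^{-o(T)}$ on all the relevant modes except one (Proposition \ref{step}). It opens a small gap above the $k$-th eigenvalue, and once there is a gap, combing can be done with no loss on that eigenvalue. Repeating the two operations at depths $T/2,T/4,\dots$ gives a maximizing sequence with a gap bounded below. A sequence for which a penalized gap is largest cannot lose area.

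Some ingredients are borrowed. Cutting along gradient lines is the ``effectless cutting'' of Weinberger \cite{W2}. The induction on $k$ is in the spirit of Wolf and Keller \cite{WK}, and the use of stable neighborhoods comes from the optimization of eigenvalues in a conformal class (see \cite{KNPP}).

Section \ref{prel} introduces loaded domains, and Section \ref{norm} normalizes maximizing sequences. Combing is studied in Section \ref{comb} and the filling of a bay in Section \ref{bay}. Theorem \ref{main} is proved in Section \ref{end}. The Appendix contains a lemma on logarithmic potentials.

\section{Notation and Preliminaries}\label{prel}
The letters $c,C$ denote positive constants which may change from line to line. We set $Q_\Om(\phi):=\int_\Om(|\nabla\phi|^2-\phi^2)$. The \emph{index} of a quadratic form is the largest dimension of a subspace on which it is negative definite. By scaling,
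$$
M_k:=\sup_{\Om\in\mathcal S}|\Om|\mu_k(\Om)=\sup\{|\Om|:\Om\in\mathcal S,\ Q_\Om\text{ has index}\le k\},\qquad M_0=0 .
$$
Functions on a simply connected domain are identified with functions on the unit disc through a conformal map $f$ defined on $\D$. Near $\partial\D$ we write $z=e^{i(x+iy)}$ and call $y$ the \emph{height} of $z$. We put $\D_t:=\{y>e^{-t}\}$, and denote by $B(\xi,\rho)$ the half-discs centered at $\xi\in\partial\D$ in the coordinates $(x,y)$. The notation $B_\rho(x)$ is reserved for discs in the physical plane.

\begin{lemma}\label{smooth}
If $\Om=f(\D)$ has finite area, then $\liminf_{r\to1}\mu_k(f(r\D))\ge\mu_k(\Om)$.
\end{lemma}

\begin{proof}
We may assume $\mu:=\mu_k(\Om)>0$. Then $H^1(\D)$ embeds in $L^2(|f'|^2)$, and by the spectral theorem there are continuous functionals $\ell_1,\dots,\ell_k$ on $H^1(\D)$ with
$$
\int\phi^2|f'|^2\le\mu^{-1}\int|\nabla\phi|^2+\sum\ell_i(\phi)^2 .
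$$
By subharmonicity, $|f'(rz)|^2$ is at most the average of $|f'(e^{i\theta}z)|^2$ against the Poisson kernel $P_r(\theta)$. Apply the inequality to the rotations of $\phi$ and average. The rotated functionals tend to $\ell_i$ in norm as $\theta\to0$, so the inequality holds for $f(r\,\cdot)$ with an error $o(1)\|\phi\|_{H^1(\D)}^2$. On $\bigcap\ker\ell_i$, which contains no nonzero constant, the error is $o(1)\int|\nabla\phi|^2$.
\end{proof}

In particular Kr\"oger's bound \cite{Kr} gives $M_k\le8\pi k$.

\vskip10pt\noindent{\bf Loaded domains.}
A \emph{loaded domain} is a pair $(G,\beta)$, where $G$ is a piecewise smooth Lipschitz Jordan domain and $0\le\beta\in L^\infty(\partial G)$. We set
$$
Q(\phi):=Q_G(\phi)-\int_{\partial G}\beta\phi^2,\qquad
\fs(\psi):=\int_{\R^2\setminus G}(|\nabla\psi|^2+1-\psi^2)+\int_{\partial G}\beta\psi^2,
$$
and we call $\as:=|G|+\min_{0\le\psi\le1}\fs(\psi)$ the \emph{total area}. This is a standard obstacle problem. A minimizer $h$ is positive and locally $C^{1,1}$, the function $1-h$ has compact support, and
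$$
-\Delta h=h1_{\{h<1\}}\ \text{ outside }\overline G,\qquad\partial_nh=\beta h\ \text{ on }\partial G,
$$
where $n$ is the outer normal to $G$. The \emph{flux} $j:=-\nabla\log h$ satisfies $\Div j=1_{\{h<1\}}+|j|^2$. We shall often use the identity
\begin{equation}\label{square}
|\nabla\psi+j\psi|^2=|\nabla\psi|^2-(\Div j-|j|^2)\psi^2+\Div(j\psi^2).
\end{equation}
It gives
\begin{equation}\label{rem}
\fs(\psi)=|\{h<1\}|+\rs(\psi)+\int_{\{h=1\}}(1-\psi^2),\qquad\rs(\psi):=\int_{\R^2\setminus G}|\nabla\psi+j\psi|^2 .
\end{equation}
Thus $h$ is characterized by its equation, and $\as=|G|+|\{h<1\}|$. As a function of $\beta$, $\as$ is concave with derivative $h^2$.

Rounding the corners of $G$, and replacing $\beta$ by a smooth positive function, changes $\as$, $h$ and any finite number of eigenvalues and eigenspaces as little as we wish (uniformly, for the functions). We do this tacitly after each operation, at a scale so small that no estimate is affected.

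\vskip10pt\noindent{\bf Orbits.}
The flow of $j$ expands area in $\{h<1\}$, so almost every forward orbit ends at a point of $\partial G$, its \emph{root}. Let $\PP$ be the measure on orbits whose starting point has distribution $\Div j\,dx$. Parametrize a point by its root $\xi$ and by $\tau:=\int(|j|+|j|^{-1})\,ds$, the integral being taken along its orbit. By Liouville's formula $\Div j\,dx=\beta(\xi)e^{-\tau}d\xi\,d\tau$. Hence the roots have distribution $\beta$, the quantity $\tau$ and the length have exponential tails, and
\begin{equation}\label{orb}
\int\Big(\int_\gamma F\,ds\Big)d\PP(\gamma)=\int F|j|\,dx\qquad(F\ge0).
\end{equation}
A \emph{level arc} is a component of a regular level set of $h$. It is closed or has its ends on $\partial G$. Its flux $\int|j|\,ds$ is the measure of the orbits that cross it.

For $A\subset\{h<1\}$ let $\beta_A\le\beta$ be the image of $1_Adx$ under the root map. If $\tau\le L$ on $A$, integration of $\partial_s\psi+|j|\psi$ along orbits and \eqref{orb} give
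\begin{equation}\label{transport}
\int\beta_A\psi^2\le2\int_A\psi^2+2L\,\rs(\psi).
\end{equation}

\begin{lemma}\label{real}
If the form $Q$ of a loaded domain has index at most $k$, then $\as\le M_k$.
\end{lemma}

\begin{proof}
Take finitely many disjoint closed arcs of $\partial G$, and let each flow backwards inside $\{h<1\}$ for a finite time. The resulting boxes are disjoint, and can be chosen to cover $\{h<1\}$ up to a set of arbitrarily small area. Attaching them to $G$ gives a Jordan domain $\Om$. The flux is tangent to the sides of a box and enters through its free end. By \eqref{square}, the box over an arc $I$ contributes at least $-\int_I\beta\phi^2$ to $Q_\Om(\phi)$. So $Q_\Om(\phi)\ge Q(\phi|_G)$, and $|\Om|\le M_k$.
\end{proof}

\section{Normalization of maximizing sequences}\label{norm}
Let $G_n$ be Lipschitz Jordan domains of bounded area, and let $X_n\subset\partial G_n$ consist of a bounded number of arcs. We say that the sequence has \emph{type $l$} if
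\begin{itemize}
\item $Q_{G_n}$ has index at most $l$ on the functions vanishing on $X_n$;
\item there are $0\le\chi_n\le1$ vanishing on $X_n$ with $\int_{G_n}(|\nabla\chi_n|^2+1-\chi_n)\to0$.
\end{itemize}
Choose $f_n:\D\to G_n$ so that $m_n:=|f_n'|^2dz$ has barycenter $0$. A relatively open subset of $\overline\D$ is \emph{stable} if $Q_{G_n}\ge0$ on the functions supported in it and vanishing on $X_n$. Along a subsequence, $m_n\rightharpoonup m$, and each disc, half-disc or half-annulus in a countable dense family is either eventually stable or eventually unstable. A point is \emph{unstable} if all its neighborhoods are eventually unstable. Unstable points and atoms of $m$ lie on $\partial\D$.

\begin{lemma}\label{split}
For a sequence of type $l$ we have $m(\overline\D)\le M_l$. If $m$ has an atom, then $m(\overline\D)\le M_i+M_{l-i}$ for some $1\le i<l$. If $m\ne0$ has no atom and there is an unstable point, then $m(\overline\D)\le M_{l-1}$.
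\end{lemma}

\begin{proof}
We have $M_i+M_{l-i}\le M_l$ by Lemma \ref{smooth} and by taking disjoint unions. If $m\neq0$ then $Q_{G_n}(\chi_n)<0$, so $l\ge1$. We argue by induction on $l$.

An atom $\xi$ carries at most half of the mass. Let $\rho_n\to0$ so slowly that $m_n(B(\xi,\rho_n^2))$ and $m_n(B(\xi,\sqrt{\rho_n}))$ both tend to $m(\{\xi\})$. Cut along the semicircle of radius $\rho_n$ and add it to $X_n$. Logarithmic cutoffs show that the two pieces have types $i,l-i\ge1$ along a subsequence, and the induction hypothesis applies.

Let now $m\ne0$ have no atoms. The arcs of $X_n$ shrink to points. Otherwise $\chi_n\to0$ in $H^1(\D)$, and the products of $\chi_n$ with $l+1$ disjoint bump functions charged by $m$ violate the index bound. Let $\xi$ be one of these limit points or one of the (at most $l$) unstable points. By the index bound there is $\rho_0$ such that every half-annulus $B(\xi,\rho_0)\setminus\overline{B(\xi,\rho)}$ is eventually stable.

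Use coordinates $(s,\theta)$ with $s=\log(\rho_0/\rho)$, and reflect across $\partial\D$. On a stable range $0<s<s_n$, with $s_n\to\infty$, the first eigenfunction $\psi>0$ satisfies $-\Delta\psi\ge\psi m_n$. Its angular mean $\bar\psi$ is concave; normalize $\bar\psi(1)=1$. On $2\le s\le s_n/2$ we then have $\psi\ge c$ and $\bar\psi'\ge-2\bar\psi/s_n$, and $\Delta\psi$ has bounded mass. The Green function of the cylinder gives
$$
\int_3^{s_n/3}\|\partial_s\psi-\bar\psi'\|_{L^{3/2}(d\theta)}\,ds\le C.
$$
Since $\int ds/s$ diverges, for each $\eps>0$ there is $s\in[1/\eps,C_\eps]$ at which this norm is at most $\eps/s$. Remove the half-disc bounded by this semicircle, for each $\xi$, and call $G_n'$ what is left. For $\phi$ supported in $B(\xi,\rho_0)$, \eqref{square} and the trace inequality give
$$
Q_{G_n'}(\phi)\ge-C\frac\eps s\|\phi(s,\cdot)\|_{L^6}^2\ge-C\eps\int|\nabla\phi|^2 .
$$
Take a quadratic partition of unity, made of functions of $\log s$, which separates the cuts from the complement of small neighborhoods of the points $\xi$. By Hardy's inequality the localization error is $o_\eps(1)\|\phi\|^2_{H^1}$, with the norm taken in the disc. Each unstable point carries a negative direction disjoint from the main part. So $Q_{G'_n}+o_\eps(1)\|\cdot\|_{H^1}^2$ has index at most $l$ minus the number of unstable points.

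Finally, this $H^1$ norm is bounded by $C\|\phi\|_{H^1(G_n')}$. To control the mean $\bar\phi$, apply stability to $\zeta(\phi-\bar\phi)$, where $\zeta$ is a fixed bump function with stable support, away from the points $\xi$, and charged by $m$. The claims follow by scaling and letting $\eps\to0$.
\end{proof}

\begin{proposition}\label{start}
Assume that
\begin{equation}\label{strict}
M_k>M_i+M_{k-i}\qquad\text{for }1\le i<k.
\end{equation}
Then there are smooth Jordan domains $\Om_n=f_n(\D)$ with $\mu_k(\Om_n)\ge1$ and $|\Om_n|\to M_k$, such that $f_n(0)=0$ and $f_n$ converges locally uniformly to a conformal map $f$. Moreover there are $\Lambda>0$ and a totally disconnected compact set $K\subset f(\D)$ of positive area with $Q_{\Om_n}(\phi)+\Lambda\int_K\phi^2\ge0$.
\end{proposition}

\begin{proof}
By \eqref{strict} and Lemma \ref{smooth} there is a maximizing sequence of smooth Jordan domains, and by Lemma \ref{split} it has no unstable point. A partition of unity gives $Q_{\Om_n}(\phi)\ge-C\int_\D\phi^2$. If $f_n$ tended to $0$, Euclidean logarithmic cutoffs vanishing on $f_n(\frac12\D)$ would give $|\Om_n|\to0$.

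The first eigenfunction $\psi$ of $Q_{\Om_n}$ relative to $\int_\D\phi^2$ satisfies $-\Delta\psi+C\psi\ge0$ with Neumann conditions. After normalization, $\psi\ge c$ and $\|\psi\|_{L^8}\le C$. Sobolev's inequality for $\phi/\psi$ gives $\|\phi\|_{L^4(\D)}^2\le C(Q_{\Om_n}(\phi)+C\int_\D\phi^2)$. If $\D\setminus f^{-1}(K)$ has small enough measure, its contribution to the last integral is absorbed by the left-hand side.
\end{proof}

\section{Combing}\label{comb}
Until the proof of Theorem \ref{main} we assume \eqref{strict}, write $M=M_k$, and fix $K$ and $\Lambda$. We also fix a connected compact set $K'\subset f(\D)$ containing $K$ and $0$, and $r_0>0$ with $\dist(K',\partial f(\D))>2r_0$.

For a loaded domain with $G\supset K'$ let $r:=\dist(K',\partial G)$, and let $\lambda_0<\lambda_1\le\dots$ be the min-max values of $Q(\phi)/\int_K\phi^2$. We work in the class
$$
\cs:=\{(G,\beta):\ r\ge r_0/2,\ \ \lambda_0\ge-3\Lambda,\ \ |G|\le2M\}.
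$$
Constants are uniform in $\cs$, and in any class defined by slightly weaker bounds. The form $Q$ has index at most $k$ exactly when $\lambda_k\ge0$. The \emph{deficit} is
$$
d:=(M-\as)^++\lambda_k^- .
$$
The maps $f:\D\to G$ with $f(0)=0$ form a normal family. Given a sequence in $\cs$, we pass to a subsequence along which they converge, and call the image of the limit the \emph{kernel}. We write $G_n\to\Om$ if $|G_n|\to|\Om|$ and every compact subset of $\Om$ is eventually contained in $G_n$.

Let $g>0$ be the first eigenfunction, with $\int_Kg^2=1$. Let $m$ be the measure $1_Gdx+\beta\,ds$, seen on $\overline\D$, and let $\nu:=gm$. We always write $v=\phi/g$, so that
$$
Q(\phi)=\int g^2|\nabla v|^2+\lambda_0\int_K\phi^2 .
$$
We set $\nn(\phi):=\int g^2|\nabla v|^2+\int_K\phi^2$. Let $V$ be the span of the eigenfunctions with eigenvalue at most $\lambda_{k+1}+1$, with the norm of $L^2(K)$.

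Harnack's inequality, the minimum principle and the equation for $g$ give $g\ge c$ and $\nu(\overline\D)\le C$. The bound on $\lambda_0$, applied to $v$ and to logarithmic cutoffs, gives
\begin{equation}\label{basic}
\|v\|_{H^1(\D)}^2+\int v^2dm\le C\nn(\phi),\qquad m(B(\xi,\rho))\le\frac C{\log(2/\rho)} .
\end{equation}
In particular $\lambda_{k+1}$ and $\dim V$ are bounded. Euclidean logarithmic cutoffs, inserted also in \eqref{square}, give
\begin{equation}\label{tight}
|(G\cup\{h<1\})\setminus B_R(0)|+\int_{\partial G\setminus B_R(0)}\beta\le\frac C{\log R}.
\end{equation}

\begin{lemma}\label{modes}
There is $q>2$ such that, for every unit $\phi\in V$, $\|v\|_{W^{1,q}(\D)}\le C$. There is also a set $Z\subset\overline\D$ of at most $C$ points, depending on $\phi$, with $|v|\ge c\dist(\cdot,Z)^C$ on $\partial\D$. Consequently
\begin{equation}\label{uc}
\int\omega\phi^2\ge c\,e^{-C/b}\qquad\text{if }0\le\omega\le\beta\text{ and }\int\omega=b .
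\end{equation}
\end{lemma}

\begin{proof}
Reflect $g$ and $v$ evenly. Near $\partial\D$ the function $g$ is superharmonic and $\Div(g^2\nabla v)=0$. By the weak Harnack inequality in the plane, the mean of $g^a$ on a disc is at most $C_a(\inf g)^a$ for every $a<\infty$. So Caccioppoli's inequality, H\"older's inequality and the Sobolev--Poincar\'e inequality bound the $L^2$ mean of $\nabla v$ on a disc by its $L^{4/3}$ mean on the double disc. Gehring's lemma gives the first claim.

Define $v^*$ locally by $\nabla v^*=g^2\nabla^\perp v$, with $v^*=0$ on $\partial\D$. Both $v$ and $v^*$ are bounded in some $C^{0,\alpha}$. The function $w=gv+iv^*/g$ satisfies $\bar\partial w=(\bar\partial\log g)\bar w$, and $\nabla\log g$ is bounded in $L^2$. By the similarity principle with square integrable coefficient \cite{BBC}, $w=e^sH$ with $H$ holomorphic and $s$ bounded in $H^1$.

The functions $H$ form a normal family which does not accumulate at $0$. Indeed, a limit of the functions $\phi$ is continuous, is not identically zero on $K$, and solves the Helmholtz equation off $K$; the complement of $K$ is connected and dense, so the limit cannot vanish on an open set. Hence $|H|\ge c\dist(\cdot,Z)^C$ near $\partial\D$, with $\#Z\le C$.

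Let $\xi\in\partial\D$, $\varrho=\dist(\xi,Z)$ and $\delta<\varrho/2$. The set $B(\xi,\delta)$ contains a point where $|s|+|\log g|\le C\sqrt{\log(1/\delta)}$. Therefore $|v(\xi)|\ge c\varrho^C\delta^{\alpha/2}-C\delta^\alpha$, and we take for $\delta$ a small multiple of a large power of $\varrho$. Finally, by \eqref{basic}, half of $\omega$ lies at distance at least $e^{-C/b}$ from $Z$.
\end{proof}

We shall use the following remark. If $0\le P\le C\nn$ is a quadratic form, then $P(\phi)\ge\frac12P(\phi_V)-C\nn(\phi-\phi_V)$, where $\phi_V$ is the projection on $V$. So for $0<t\le c$ and $i\le k+1$,
\begin{equation}\label{pert}
\lambda_i(Q+tP)\ge\lambda_i\big((Q+\tfrac t2P)|_V\big).
\end{equation}

Fix a small $c_0>0$. A point $(x,y)$ is \emph{heavy} if $\nu(B(x,2y))\ge y^{c_0}$. At a point which is not heavy, $y|f'|\le Cy^{c_0/2}$. A \emph{tent} is a set $\{y<\rho-|x-\xi|\}$. The next lemma is proved in the Appendix.

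\begin{lemma}\label{tent}
Let $(\xi,\delta)$ be heavy, with $\delta$ small. Let $\psi$ solve $-\Delta\psi=\psi m$ in $B(\xi,\sqrt\delta)$, with the natural boundary condition and with $\frac12\le\psi/g\le2$. Then $(\xi,\delta)$ lies in a tent of height at most $2\delta^{0.6}$, on whose sides $-\nabla\psi$ points strictly outwards.
\end{lemma}

We define two ways of \emph{combing at depth $T$}, for large $T$.
\begin{itemize}
\item[(A)] Take $\psi=g$ and cover the heavy points of height at most $e^{-T}$ by finitely many tents given by Lemma \ref{tent}. These points form a compact subset of $\D$.
\item[(B)] Let $u=gv_0$ be a unit eigenfunction for $\lambda_k$, with $v_0\in C^{0,\alpha}$. Do the same only for the heavy points where $|v_0|\ge y^{\alpha/4}$, taking for $\psi$ a multiple of $u$.
\end{itemize}
Let $\Sigma$ be the union of the tents, and $U:=\D\setminus\overline\Sigma$. Then $U\supset\D_{T/2}$, and $U$ is the region above a $1$-Lipschitz graph. The combed domain is $G'=f(U)$, with load $\partial_n\psi/\psi>0$ on the new boundary and $\beta$ elsewhere. Extend $j$ to $f(\Sigma)$ as $-\nabla\psi/\psi$. By \eqref{square} and \eqref{rem}, the new exterior solution $h'$ satisfies
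\begin{equation}\label{areagain}
\as'=\as+\int_{\R^2\setminus G'}|\nabla h'+jh'|^2+\int_{\{h=1\}}(1-h'^2)\ge\as .
\end{equation}
Call a point of $\overline U$ \emph{tame} if no heavy point of height at most $e^{-T}$ lies vertically above it.

\begin{lemma}\label{combing}
There is $c_1>0$ such that the following hold for large $T$.
\begin{itemize}
\item[(i)] Combing lowers $r,\lambda_0,\dots,\lambda_{k+1}$ by at most $e^{-2c_1T}$. In case {\rm(B)}, $\lambda_k$ is unchanged if $\lambda_{k+1}-\lambda_k>e^{-2c_1T}$.
\item[(ii)] In case {\rm(A)} all points are tame, $g\le CT$ on $G'$, and $G'$ lies within distance $Ce^{-ct}$ of $f(\D_t)$ for every $t\ge T$. Moreover, on $U$,
\begin{equation}\label{holder}
|f(z)-f(z')|\le e^{CT}|z-z'|^c .
\end{equation}
\item[(iii)] In case {\rm(B)}, the points which are not tame satisfy $|u|\le Ce^{-cT}$, and lie within $Ce^{-cT}$ of a set $Z$ of at most $C$ points. Estimate \eqref{holder} holds locally outside any fixed neighborhood of $Z$.
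\end{itemize}
The statements on \eqref{holder} remain true in the conformal coordinate of $G'$.
\end{lemma}

\begin{proof}
Let $\es_t(v):=\int_{\D_t}g^2|\nabla v|^2$, and let $\es(v)$ be the least value of $\es_\infty$ among the functions equal to $v$ on $K$. The weight $g^2$ is of class $A_1$. So weighted Sobolev functions extend from Lipschitz domains with control of the gradient \cite{Chua}. Applying this to squares of side $e^{-t}$, we extend $v$ from $\D_t$ and obtain $\es\le\es_t+C(\es_t-\es_{t-1})$. Thus $\es-\es_t\le\frac C{C+1}(\es-\es_{t-1})$, and $\es_{T/2}\ge(1-Ce^{-cT})\es$.

In case (A) the new form is $\int_Ug^2|\nabla v|^2+\lambda_0\int_K\phi^2$, and the bound on the eigenvalues follows. In case (B), extend $v$ from $U$ with comparable energy. The new form is
$$
Q(\phi)-\int_\Sigma g^2|\nabla v-v\nabla v_0/v_0|^2 .
$$
On $\Sigma$ we have $|v_0|\ge cy^{\alpha/2}$. We may take $\alpha$ small in terms of $q$. Then H\"older's inequality gives $\int_\Sigma g^2v^2|\nabla v_0/v_0|^2\le Ce^{-cT}\nn(\phi)$, and the same bound follows. The eigenvalues do not increase, and $u$ remains an eigenfunction, which gives the statement on $\lambda_k$. The bound on $r$ follows from Koebe's theorem.

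For (ii) and (iii), integrate $|f'|$ along vertical segments, and use the potential estimate
$$
g(x,y)\le C+C\int_y^1\nu(B(x,\rho))\frac{d\rho}\rho .
$$
If the lowest heavy point above $z\in\overline U$ has height $e^{-t}\le e^{-T}$, then $g(z)\le Ct$ and $|v_0(z)|\le Ce^{-\alpha t/4}$, and Lemma \ref{modes} locates $z$. The last assertion holds because the Riemann map of $U$ and its inverse are uniformly H\"older continuous.
\end{proof}

If $x$ is a density point of the complement of a kernel $f(\D)$, Koebe's theorem shows that crossing the small dyadic annuli around $x$ costs an arbitrarily large hyperbolic length. Hence
\begin{equation}\label{far}
\dist(x,f(\D_t))\ge e^{-o(t)} .
\end{equation}
Together with (ii) and Fatou's lemma, this has the following consequence.
\begin{equation}\label{init}
\parbox{0.85\textwidth}{If a sequence has kernel $\Om=f(\D)$ and is combed by (A) at a fixed depth $S$, then for large $n$ the result contains $f(\D_{S/3})$ and has area at most $|\Om|+1/S$.}
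\end{equation}

\begin{lemma}\label{conv}
In $\cs$, if $\lambda_k\ge-1/2$ then $\as\le M+C\lambda_k^--c(\lambda_k^+)^2$.
\end{lemma}

\begin{proof}
If $\lambda_k=-s$, contract $G$ by the factor $\sqrt{1-s}$, keeping the measure $\beta\,ds$. The index becomes at most $k$ and the total area is at least $(1-s)\as$, so Lemma \ref{real} applies.

If $\lambda_k=s>0$, comb by (A) at depth $T=C\log(C/s)$. Then $\lambda_k\ge s/2$ and $\int_{G'}\phi^2\le CT^2\nn(\phi)$. So a dilation by $\sqrt{1+cs/T^2}$ keeps the index at most $k$. It increases $|G'|$ by $cs/T^2\ge cs^2$, and does not decrease $\min\fs$.
\end{proof}

The next lemma says that lost area is carried over macroscopic distances.

\begin{lemma}\label{move}
Let $(G_n,\beta_n)\in\cs$ satisfy $d_n\to0$ and $G_n\to\Om$. If $A_n\subset\{h_n<1\}$ and $j_n1_{A_n}\rightharpoonup0$, then $|A_n|\to0$. This applies in particular if $\sup_{A_n}|j_n|\to0$, or if $A_n$ meets each orbit in an interval whose diameter tends to $0$ in $\PP_n$-measure.
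\end{lemma}

\begin{proof}
The last case reduces to the first by \eqref{orb} and the exponential tails of the length. We may take for $\Om$ the kernel. Suppose that $1_{A_n}\rightharpoonup\theta\ne0$, which by \eqref{tight} is the only alternative. Choose $b>0$ and a compact set $E$ of positive measure consisting of uniform density points of $\{\theta>b\}$. Since $\theta=0$ on $\Om$, \eqref{far} holds uniformly on $E$. Choose $A\subset A_n$ with $|A|\ge c$, within distance $o(1)$ of $E$, such that $\tau\le C$ on $A$ and $g\le C$ at the roots.

Fix a small $\varrho$, put $t=\varrho^{20}$, and let $n$ be large. Replace $\beta$ by $\beta-t\beta_A$. By \eqref{uc} and \eqref{pert}, $\lambda_k\ge ct$. Now comb by (A) at depth $C\log(1/t)$. We still have $\lambda_k\ge ct$, and by \eqref{far} the new domain is at distance more than $4\varrho$ from $E$. Let $h'$ be its exterior solution and $\rs':=\int|\nabla h'+jh'|^2$, where $j$ is the old flux extended to the tents. Lemma \ref{conv} and the computation leading to \eqref{areagain} give
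$$
\rs'+ct^2\le t\int\beta_Ah'^2 .
$$
By \eqref{transport}, $\rs'\le Ct\int_Ah'^2$. A covering argument and Harnack's inequality then give a point $x\in E$, which we may take independent of $n$, with
\begin{equation}\label{close}
\int_{B_{2\varrho}(x)}|j-j'|^2\le Ct,\qquad j':=-\nabla\log h' .
\end{equation}
Let $n\to\infty$. The functions $h'/h'(x)$ converge in $C^1$ on this disc to some $H$, with $c\le H\le C$ and $|\Delta H|\le C$. The hypothesis and \eqref{close} give $\int\theta^2|\nabla H|^2\le Ct$.

Put $N(\rho):=\sup_{B_\rho(x)}|\nabla H|$. Interior $C^{1,1/2}$ estimates and the density of $\{\theta>b\}$ give, for any $\eps>0$ and small $\varrho$,
$$
N(\rho/2)\le\eps\,(N(\rho)+\rho)+C_\eps\sqrt t/\rho\qquad(\rho\le\varrho).
$$
Iterating from $N(\varrho)\le C/\varrho$, we get $N(\rho)\le C\eps\rho$ for some $\rho$ comparable to $\varrho^2$. On the other hand $\Div j\ge1_{A_n}-t\beta_A\,ds$. Test this with a bump function on $B_\rho(x)$ and use \eqref{close}. We get $cb\rho^2\le C\eps\rho^2+C\sqrt t$, which is false for small $\eps$ and $\varrho$.
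\end{proof}

\section{Filling a bay}\label{bay}
This section contains the main step of the proof.

\begin{proposition}\label{step}
Let $(G_n,\beta_n)\in\cs$ and $G_n\to\Om$, with $|\Om|<M$. Let $S_n\ge T_n\to\infty$, and assume that $d_n\le e^{-c_1S_n}$ and that
$$
T_n=S_n\qquad\text{or}\qquad\lambda_{k+1}\ge e^{-c_1T_n/4}.
$$
Then for infinitely many $n$ there is a loaded domain $(G',\beta')$ such that, omitting the index $n$:
\begin{itemize}
\item[(a)] $d'\le d+2e^{-2c_1S}$, and $r,\lambda_0,\lambda_{k+1}$ decrease by at most $3e^{-2c_1T}$;
\item[(b)] $|G'|\le|G|+T^{-1/2}$ and $G'\supset f(\D_{T/3})$;
\item[(c)] $\lambda_{k+1}'\ge e^{-c_1T/8}$, and one of $\lambda_0,\lambda_{k+1}$ increases by at least $e^{-c_1T/8}$.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences freely. Constants may depend on the sequence but not on $n$.

\vskip6pt\noindent{\bf Step 1: Combing.}
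Comb by (A) at depth $S$. If $T<S$, comb the result by (B) at depth $T$. Lemma \ref{conv} gives $\lambda_k\le Ce^{-c_1S/2}$, so in this case $\lambda_{k+1}-\lambda_k\ge\gamma:=\frac12e^{-c_1T/4}$, and (B) does not change $\lambda_k$. Call the result $(G,\beta^0)$, with exterior solution $h^0$. We still have $G\to\Om$. In Steps 1 and 2 we write $G=f(U)$, in the coordinate used for the last combing.

We claim that there are $\eta_n\to0$ and $m_n=o(T)$ such that
\begin{equation}\label{pieces}
\parbox{0.85\textwidth}{$\partial G$ is a union of $m_n$ arcs, and the tame points of each arc lie in a connected subset of $\overline G$ of diameter at most $\eta_n$.}
\end{equation}
Consider the tree of dyadic intervals $Y$ over which there is a tame point of $\partial U$ of height at most $|Y|$. Let $z_Y\in U$ be the point of height $4|Y|$ over the center of $Y$, and $w_Y:=|Y||f'(z_Y)|$. Then $f(z_Y)$ is joined in $G$ to its parent by a path of length at most $Cw_Y$, and $w_Y\le C|Y|^{c_0/2}$ if $4|Y|\le e^{-T}$. Since $G\to\Om$, the sum of $w_Y^2$ over the generations beyond the $t$-th is at most $\omega(t)+o(1)$, where $\omega(t)\to0$.

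Fix $\eta$. Working from the leaves up to generation $t$, cut off a subtree as soon as it contains a descending chain with $\sum w_Y\ge\eta$. Only $CT$ terms of such a chain matter, so it has $\sum w_Y^2\ge c\eta^2/T$. We obtain at most $C2^t+CT\eta^{-2}(\omega(t)+o(1))$ subtrees, each with image of diameter at most $C\eta$. The endpoints of their top intervals divide $\partial G$ as required. Letting $t\to\infty$ and $\eta\to0$ slowly proves \eqref{pieces}.

\vskip6pt\noindent{\bf Step 2: Points which are not tame are hard to reach.}
Suppose that each point $x$ of a set $A\subset\R^2\setminus\overline G$ is joined to a non-tame point $e(x)\in\partial G$ by an exterior curve $\gamma_x$. Suppose also that $\sigma:=e_\#(1_Adx)$ has a bounded density, and that
\begin{equation}\label{family}
\int_A\Big(\int_{\gamma_x}F\,ds\Big)^2dx\le C\int F^2\qquad(F\ge0).
\end{equation}
We claim that $|A|\to0$.

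If not, then $T<S$ and we may assume $c\le|A|\le C$. By \eqref{family}, $\sigma$ is bounded in $H^{-1}(\R^2)$. The map $f$ satisfies \eqref{holder} with $S$ in place of $T$, so the logarithmic energy of $\sigma$ in the disc is at most $CS$. Discarding part of $A$, we may assume that the potential of $\sigma$ is at most $CS$, and that $\int_{\gamma_x}|j^0|\le C$. Since $g\le CS$, and by Gronwall's lemma along $\gamma_x$,
$$
\int\phi^2d\sigma\le CS^3\nn(\phi),\qquad\int_A\psi^2\le C\int\psi^2d\sigma+C\rs(\psi).
$$
Also $\int u^2d\sigma\to0$ by Lemma \ref{combing}(iii). Put $t:=\gamma S^{-7}$. If $|P|\le CS^3\nn$, the gap gives
$$
\lambda_k(Q+tP)\ge\lambda_k+tP(u)-Ct^2S^6/\gamma=\lambda_k+tP(u)-o(t).
$$
Note that $d=o(t^2)$. We may assume that one of the following two cases occurs; $L$ is a large constant.

If $A\subset\{h^0=1\}$, take the load $\beta^0+Lt\sigma$. By \eqref{rem} the total area increases by at least $t|A|$, while $\lambda_k\ge-o(t)$.

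If $A\subset\{h^0<1\}$, with $\tau\le C$ on $A$, take the load $\beta^0-t\beta^0_A+Lt\sigma$. By \eqref{rem} and \eqref{transport} the total area does not decrease, while $\lambda_k\ge ct$ by \eqref{uc}.

Both cases contradict Lemma \ref{conv}.

\vskip6pt\noindent{\bf Step 3: The best load.}
From now on we use the conformal coordinate of $G$. For large $B$, let $\beta$ maximize $\as$ under the constraints $0\le\beta\le B$ and $\lambda_i(\beta)\ge\lambda_i(\beta^0)$ for $i\le k+1$. We have $\int\beta\ge\as-|G|\ge c$.

If an admissible variation $\dot\beta$ has $\int\dot\beta\phi^2<0$ on $V\setminus\{0\}$, then $\int\dot\beta h^2\le0$. The variation $-\beta$ has this property by \eqref{uc}. Separation of convex sets gives $W=(\phi_1,\dots,\phi_l)\in V^l$, with $l\le C$, such that
$$
\beta=0\ \text{ where }|W|>h,\qquad\beta=B\ \text{ where }|W|<h .
$$
Put $p:=\|W\|_{L^2(K)}$. Then $p\le C$ by \eqref{uc}.

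Let $B\to\infty$ with $n$ fixed. Then $h\le|W|$ outside a subset of $\partial G$ of length $C/B$. Up to equicontinuous terms, $g$ is a positive single layer potential and $h$ is a negative one. So, uniformly in $B$ and in $x\in\partial G$, as $\rho\to0$,
$$
h(x)\le h(x+\rho n)+o(1),\qquad|W|(x-\rho n)\le|W|(x)+o(1).
$$
For the second inequality we used that $W/g$ is H\"older continuous and that $g(x-\rho n)\le C\log(1/\rho)$. Up to $o(1)$, the quantities $h(x+\rho n)$ and $|W|(x-\rho n)$ are the averages of $h$ and $|W|$ against the exterior and interior harmonic measures, and these two measures agree asymptotically. Hence $h\le|W|+o(1)$ on all of $\partial G$. Moreover $p$ stays away from $0$, since $\int|\nabla\log h|^2\le\int\beta\le C$.

After smoothing we have thus found, for any $\eps>0$, a load $\beta$ and $W\in V^l$ with
\begin{equation}\label{opt}
h\le|W|+\eps\ \text{ on }\partial G,\qquad\int\beta\,(|W|^2-h^2)^+\le\eps,\qquad c_G\le p\le C .
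\end{equation}
The number $\eps$ will be taken sufficiently small in terms of $G$ and $T$. From now on $h,j,\PP,g$ refer to this load. Lemma \ref{move} applies to it, and $|\{h<1\}|\to M-|\Om|>0$.

\vskip6pt\noindent{\bf Step 4: Level arcs and bays.}
Call a level arc \emph{weak} if its flux is at most $T^{-1/2}$. We claim that, for fixed $\eta>0$,
\begin{equation}\label{weak}
\parbox{0.85\textwidth}{outside a set of area $o(1)$, every weak arc has diameter at most $\eta$ and ends at tame points of $\partial G$.}
\end{equation}
By Lemma \ref{move} it suffices to consider points where $|j|\ge\delta$, for fixed $\delta$. By the coarea formula, the integral of $|j|^2$ over the weak arcs of length at least $\eta$ is at most $T^{-1/2}\eta^{-1}\int|j|\to0$. Inside a closed arc $\{h=s\}$ of diameter $\eta'$ we have $h\le s(1+C\eta'^2)$, so there $\int|j|^2=\int\log(h/s)\Div j\le C\eta'^2\int\Div j$. As $\eta'$ is arbitrary, closed weak arcs are negligible. For the arcs with a non-tame end, the coarea formula gives \eqref{family} with constant $\delta^{-2}T^{-1}$, and Step 2 applies.

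A \emph{bay at level $s$} is a Jordan domain $D$ outside $G$, bounded by a piece of a level arc $\{h=s\}$ (the \emph{top}), the two orbits issuing from its ends, and an arc $I\subset\partial G$, and lying on the lower side of its top. Its \emph{lens} $\mathcal L\subset G$ is the region between $I$ and the hyperbolic geodesic with the same ends. Put
$$
a(D):=|D\cap\{s<h<1\}|+|\mathcal L|.
$$
Let $\eps_n$ be the supremum of $\sum a(D)$ over all families of disjoint bays such that $\diam I\le\eta_n$, and such that both $\int_I\beta$ and the length of $I$ in the disc are at most $T^{-1/2}$. Then $\eps_n\to0$.

Indeed, the lenses are disjoint and leave every compact subset of $\Om$. A level arc in $D\cap\{h>s\}$ is weak, and it can end only on $I$. By \eqref{weak}, the points of these sets at distance more than $\eta$ from the corresponding $I$ have total area $o(1)$. The union of the sets $D\cap\{s<h<1\}$ meets each orbit in an interval. By \eqref{orb}, the diameter of this interval tends to $0$ in measure, and Lemma \ref{move} applies.

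We now choose $J_0=J_0(n)$ such that
\begin{equation}\label{J}
TJ_0\to\infty,\qquad TJ_0\,(\eps_n+m_n/T+T^{-1/4})\to0 .
\end{equation}

\vskip6pt\noindent{\bf Step 5: Many level arcs have flux at least $J_0$.}
Apply Lemma \ref{move} to $\{h<1\}$, and recall \eqref{tight}. We find a fixed strip between two parallel lines, and a family of orbits of measure at least $c$, which cross the strip and have their roots at distance at least $c_2>0$ from it. Let $X$ be the set of points which lie on a level arc of flux at least $J_0$ and are at distance at least $c_2$ from their root. We claim that $|X|\not\to0$.

Suppose that $|X|\to0$. The last crossings of the strip by our orbits are linearly ordered. Some of them divide the strip into at least $c/J_0$ consecutive lanes, each containing crossings of measure $2J_0$. By \eqref{weak} and \eqref{orb}, at least half of the lanes contain a point of the middle third of the strip whose level arc has flux less than $J_0$, stays in the strip, and has a tame end. This arc cannot traverse a whole lane. So at least $c/J_0$ different lanes contain a tame point near the middle third. Each connected set in \eqref{pieces} is disjoint from the dividing orbits, and so accounts for at most one lane. Hence $m_n\ge c/J_0$, against \eqref{J}.

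\vskip6pt\noindent{\bf Step 6: Choice of the bay.}
Let $Z$ be the union of the set given by Lemma \ref{combing}(iii) and the set given by Lemma \ref{modes} for the largest component of $W$. Call an orbit \emph{good} if $\tau\le L$ and its root lies in $B_L(0)$, is at distance at least $1/L$ from $Z$, and satisfies $g\le L$ and $|h-|W||\le p/T$. By \eqref{basic}, \eqref{tight} and \eqref{opt}, the other orbits have small measure if the constant $L$ is large. Along good orbits $cp\le h\le Cp$.

By Step 5 and Lemma \ref{move}, $\int_X|j|^2\ge c$. Also $\int_{\{h>1-\delta\}}|j|^2\le C\delta$ and $\int|j|\le C$. So the coarea formula gives a level $s\le1-c$, comparable to $p$, such that $\{h=s\}$ has length at most $C$, and the good orbits crossing $X\cap\{h=s\}$ have measure at least $c$.

At most $C/J_0$ level arcs are involved. Let $J=c'J_0$ with $c'$ small. Using points of $X$ on good orbits, mark off on these arcs at least $c/J$ pieces, each crossed by good orbits of measure between $J$ and $2J$. The marked part of each level arc, with the orbits issuing from its marked points, is a tree attached to $\partial G$. These trees are disjoint and cut the exterior of $G$ into faces. The incidence graph of trees and faces is itself a tree. So all but $C/J_0$ of the pieces are tops of pairwise disjoint bays.

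By averaging and \eqref{J}, one of these bays $D\subset B_C(0)$ has the following properties:
\begin{itemize}
\item the length of its top, the length of $I$ in the disc, and $\int_I\beta$ are at most $CJ$;
\item $I$ lies in one of the arcs of \eqref{pieces}; being far from $Z$, it is tame, so $\diam I\le\eta_n$;
\item $a(D)\le C\eps_nJ=o(1/T)$.
\end{itemize}
Its top is at distance at least $c_2/2$ from $I$.

\vskip6pt\noindent{\bf Step 7: We have $h<1$ in $D$.}
At an end $\xi$ of $I$ we have $g(\xi)\le L$, so $\nu(B(\xi,\rho))\le C/\log(1/\rho)$. The potential representation gives $g(z)\le g(\xi)+o(1)$ for $z$ near $\xi$ in a nontangential cone. The function $|W|/g$ is constant on $\mathcal L$ up to a factor $1+o(1)$. Hence $|W|\le t_0$ on the geodesic bounding $\mathcal L$, for some $t_0\ge s$ with $t_0=(1+o(1))s$.

For $t\ge t_0$ let $\zeta:=(|W|-t)^+$ on $\mathcal L$ and $\zeta:=(h-t)^+$ on $D$. Put
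$$
E_t:=\{\zeta>0\}\cap\big(\mathcal L\cup\{h<1\}\big),\qquad\mathcal D_t:=\int_{\mathcal L}|\nabla\zeta|^2+\int_D|\nabla\zeta|^2 .
$$
Test with $\zeta$ the inequality $-\Delta|W|\le|W|$ and the equation for $h$, and add. By \eqref{opt} the two terms on $I$ contribute at most $C\eps$, so
\begin{equation}\label{energy}
\mathcal D_t\le\int_{E_t}\zeta(\zeta+t)+C\eps .
\end{equation}
Put $\ell(a):=a(T+\log(1/a))$. We claim that for $E\subset\mathcal L\cup D$ with $|E|\le a\le1/2$,
\begin{equation}\label{sob}
\int_E\zeta^2\le C\ell(a)\,\mathcal D_t+C\eps .
\end{equation}
Let $H$ be the harmonic function in $D$ with the boundary values of $\zeta$. Trudinger's inequality handles $\zeta-H$. By Jensen's inequality and \eqref{opt},
$$
\int_{E\cap D}H^2\le\int_I(\zeta|_{\mathcal L}+\eps)^2d\sigma,
$$
where $\sigma$ is the balayage of $1_{E\cap D}dx$ on $\partial D$. Beurling's estimate gives $\sigma(B_\rho(x))\le C\sqrt\rho$. By \eqref{holder}, in the disc both $\sigma|_I$ and $1_{E\cap\mathcal L}dx$ give mass at most $\min\{a,e^{CT}\rho^c\}$ to balls of radius $\rho$. Their logarithmic potentials are therefore at most $C\ell(a)$. Since $\zeta|_{\mathcal L}$ vanishes on the geodesic, \eqref{sob} follows.

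Let $a_0=o(1/T)$ be a positive bound for $a(D)$, and let $a_i=2^{-i}a_0$. If $|E_t|\le a_i$, then \eqref{energy} and \eqref{sob} give, for $\eps$ small in terms of $a_i$ and $c_G$,
$$
\mathcal D_t\le Ct^2a_i\ell(a_i),\qquad\int_{E_t}\zeta^2\le Ct^2a_i\ell(a_i)^2 .
$$
So $|E_{t'}|\le a_{i+1}$ for $t'=t(1+C\ell(a_i))$. As $\sum\ell(a_i)=o(1)$, all these levels are below $1-c/2$. After a number of steps depending only on $G$, the energy of $(h-t)^+1_D$ is as small as we wish. This function is supported in $B_C(0)$, and is a subsolution of $-\Delta\zeta\le1$ with Neumann condition on the smooth curve $\partial G$. The local maximum principle makes it less than $c/4$. Thus $h<1$ in $D$.

\vskip6pt\noindent{\bf Step 8: The gain.}
Let $G'$ be the Jordan domain obtained by joining $D$ to $G$ along $I$. Give it the load $|j|$ on the top, $0$ on the two orbits, and $\beta$ elsewhere. Then $h$ is still the exterior solution, so $\as'=\as$ by Step 7. Also $\int_D(1+|j|^2)\le\int_I\beta\le CJ$. By \eqref{square},
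$$
Q'(\phi)=Q(\phi|_G)+\rs_D(\phi),\qquad\rs_D(\phi):=\int_Dh^2|\nabla(\phi/h)|^2 .
$$
This proves (a) and (b).

Consider the circles centered at a point of $I$ with radii between $c_2/8$ and $c_2/4$. One of them contains a crosscut $\Gamma$ of $D$ which separates the top from $I$, and on which
$$
\int_\Gamma(1+|j|^2)\le CJ,\qquad\int_\Gamma h^2|\nabla(\phi/h)|^2\le C\rs_D(\phi).
$$
All the good orbits through the top meet $\Gamma$. So $h$ is comparable to $p$ on $\Gamma$, and the oscillation of $\phi/h$ on $\Gamma$ is at most $Cp^{-1}\rs_D(\phi)^{1/2}$. Let $\omega\le\beta$ be the distribution of the roots of these orbits. Integrating along them from $\Gamma$ and using \eqref{orb}, we get
$$
P(\phi):=\min_{b\in\R}\int\omega\,(\phi-bh)^2\le C\rs_D(\phi).
$$
We have $P\le C\nn$, because $g\le L$ at good roots. The form $P$ differs from $\int\omega\phi^2$ by a form of rank one, and $\int\omega\ge J$. By \eqref{uc} and \eqref{J}, all the eigenvalues of $P|_V$ but one are at least $ce^{-C/J}=e^{-o(T)}$. By \eqref{pert} and Lidskii's inequality, for $i<l\le k+1$,
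$$
\lambda_i'+\lambda_l'\ge\lambda_i(\beta)+\lambda_l(\beta)+e^{-o(T)} .
$$
The pairs $(k,k+1)$ and $(0,k+1)$ give (c).
\end{proof}

\section{The existence result}\label{end}
\begin{proposition}\label{noloss}
There is a sequence in $\cs$ with $d_n\to0$ whose kernel has area at least $M$.
\end{proposition}

\begin{proof}
Suppose that all such kernels have area less than $M$. Set
$$
\Phi:=\lambda_{k+1}^+\,(\lambda_0+2\Lambda)^+\,(r-r_0)^+ .
$$
Each factor is bounded in $\cs$. Let $\Phi(\delta)$ be the supremum of $\Phi$ over the elements of $\cs$ with $d\le\delta$, and let $\Phi_*:=\lim_{\delta\to0}\Phi(\delta)$.

\vskip6pt\noindent{\bf Step 1: $\Phi_*>0$.}
Let $\Om$ be the kernel of the sequence of Proposition \ref{start}. For each large $S$, comb a sufficiently late term by (A) at depth $S$, as in \eqref{init}. Then perform successive improvements satisfying (a)--(c) of Proposition \ref{step}, with this $S$ and with $T=S,S/2,S/4,\dots$, for as long as possible.

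The values of $T$ at which the process stops are bounded as $S\to\infty$. Otherwise we consider the domains reached at values $T_n\to\infty$. Their deficits are at most $CSe^{-2c_1S}\le e^{-c_1S}$. The accumulated losses in $r$ and $\lambda_0$, and the accumulated increase of area, tend to $0$. By (b) and Koebe's theorem, the step at depth $T$ removes at most a layer of width $Ce^{-cT}$ from a fixed smooth subdomain of $\Om$. So these domains lie in $\cs$ and converge to $\Om$. By (c) they satisfy the gap condition, unless $T_n=S_n$. Proposition \ref{step} then allows a further step, a contradiction.

We may thus stop at a value of $T$ between $T_*$ and $2T_*$, with $T_*$ large and independent of $S$. The resulting domains have $\Phi\ge c$, and their deficits tend to $0$ as $S\to\infty$.

\vskip6pt\noindent{\bf Step 2: Conclusion.}
Take a sequence with $d\to0$ and $\Phi\to\Phi_*$, and let $\Om$ now be its kernel. Let $T_n=n$, and choose $S_n\ge n$ so large that $\Phi(e^{-c_1S_n})\le\Phi_*+e^{-c_1n}$. Combing late terms by (A) at depth $S_n$ gives loaded domains which converge to $\Om$, with
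$$
d\le2e^{-2c_1S_n},\qquad\Phi\ge\Phi_*-Ce^{-2c_1S_n}.
$$
The three factors of $\Phi$ are bounded below. By Proposition \ref{step} there are elements of $\cs$ with deficit at most $e^{-c_1S_n}$ and $\Phi\ge\Phi_*+ce^{-c_1n/8}$. This contradicts the choice of $S_n$.
\end{proof}

\begin{lemma}\label{bounded}
The kernel of a sequence in $\cs$ with $d_n\to0$ is bounded.
\end{lemma}

\begin{proof}
Let $a(R):=\limsup_n|(G_n\cup\{h_n<1\})\setminus B_R(0)|$. By \eqref{tight}, $a(R)\to0$. It suffices to show that, for small $\delta$ and large $R$, $a(R)\le\delta^5$ implies $a(R+4\delta)\le(\delta/2)^5$.

Comb by (A) at depth $T=1/\delta$. Outside $B_{R+\delta/2}(0)$ the domain $G_n$ contains no disc of radius $\delta^{5/2}$. So $f_n(\D_T)\subset B_{R+\delta}(0)$, and the combed domain lies in $B_{R+2\delta}(0)$. By Lemma \ref{conv}, the two integrals in \eqref{areagain} are at most $Ce^{-c/\delta}$ for large $n$. Hence the subharmonic function $1-h'$ has integral at most $C\delta^5$ outside $B_{R+2\delta}(0)$. By the quadratic nondegeneracy of the obstacle problem, $h'=1$ outside $B_{R+3\delta}(0)$. So there $\int|j|^2\le Ce^{-c/\delta}$. Testing $\Div j\ge1_{G_n\cup\{h_n<1\}}$ with a radial cutoff gives $a(R+4\delta)\le Ce^{-c/\delta}$.
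\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $k$ that there is a bounded $\Om\in\mathcal S$ with $|\Om|\ge M_k$ for which $Q_\Om$ has index at most $k$. Such a set has at most $k$ components, and is a maximizer.

If \eqref{strict} fails for some $i$, take the disjoint union of translates of the sets found for $i$ and $k-i$. Otherwise let $\Om=f(\D)$ be the kernel given by Proposition \ref{noloss}, which is bounded by Lemma \ref{bounded}. Suppose that $Q_\Om$ is negative definite on a space of dimension $k+1$. Seen in the disc, this is a subspace of $H^1(\D)$ on which
$$
\int_\D|\nabla\phi|^2-\int_{\D_t}\phi^2|f'|^2
$$
is negative definite for large $t$. Since $f_n'\to f'$ uniformly on $\D_t$, it follows that $\lambda_k(G_n,\beta_n)\le-c$ for large $n$. This contradicts $d_n\to0$.
\end{proof}

\section{Appendix: proof of Lemma \ref{tent}}
We use the complex coordinate $x+iy$, with $\xi=0$. Let $\tilde\nu:=\psi m$ and $N(\rho):=\tilde\nu(B(0,\rho))$. Then $N(2\delta)\ge\frac12\delta^{c_0}$ and $N(\sqrt\delta)\le C$. Apply the maximal inequality to the increments of $\log N$ over dyadic scales. We find $\rho\in[\delta^{0.9},\delta^{0.6}]$ such that
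\begin{equation}\label{slow}
|\log N(2^i\rho)-\log N(\rho)|\le Cc_0|i|\qquad\text{whenever }2\delta\le2^i\rho\le\sqrt\delta .
\end{equation}
After reflection, $\psi$ is the logarithmic potential of $\tilde\nu$ and of its mirror image, plus a harmonic function. Near $0$ the gradient of the latter is at most $C\delta^{-1/2}\log(1/\delta)=o(N(\rho)/\rho)$.

Let $\nu'$ be the part of $\tilde\nu$ in $\{\rho/8<|\zeta|<8\rho\}$. By \eqref{slow}, its mass $\|\nu'\|$ is at most $Cc_0N(\rho)$. Summing over the other dyadic annuli, we get for $\rho/2\le|z|\le2\rho$
$$
\Big|\nabla\psi(z)+\frac{N(\rho)}\pi\frac z{|z|^2}\Big|\le(Cc_0+o(1))\frac{N(\rho)}\rho+\Big|\int\Big(\frac1{z-\zeta}+\frac1{z-\bar\zeta}\Big)d\nu'(\zeta)\Big| .
$$
We bound the last term for $z$ in the cone $\{y\ge|x-a|\}$, with $a\in\R$. The function $\int(z-\bar\zeta)^{-1}d\nu'$ is holomorphic in the upper half-plane and has negative imaginary part. So its nontangential maximal function has weak $L^1$ norm at most $C\|\nu'\|$. Moreover,
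$$
\int\Big|\frac1{z-\zeta}-\frac1{z-\bar\zeta}\Big|d\nu'(\zeta)\le C\int\frac{\operatorname{Im}\zeta}{|a-\zeta|^2}\,d\nu''(\zeta),
$$
where $\nu''$ is the part of $\tilde\nu$ in $\{\rho/16<|\zeta|<16\rho\}$. This holds pointwise for the kernels when $|\zeta-z|\ge y/2$. On the remaining disc it holds because the density of $\tilde\nu$ is comparable to a constant, by the theorems of Koebe and Harnack. The right-hand side has norm at most $Cc_0N(\rho)$ in $L^1(da)$.

Hence there is $a\in[\rho,2\rho]$ such that the last term is at most $Cc_0N(\rho)/\rho$ on the cones at $a$ and at $-a$. If $c_0$ is small, $-\nabla\psi$ makes an angle less than $\pi/8$ with the radial direction on the sides of the tent $\{y<a-|x|\}$. It therefore points strictly out of this tent, which contains $(0,\delta)$. \qed

\end{document}
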